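\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hcentering,vcentering,total={5.9in,8.2in}]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\slk}{sl}

\title{Every closed orientable $3$-manifold admits a contact sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
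A contact sphere on a $3$-manifold is a triple of $1$-forms whose non-trivial constant linear combinations are all contact forms. Geiges and Gonzalo proved in 1997 that pairs with this property exist on every closed orientable $3$-manifold. We settle the existence problem for triples: every closed oriented $3$-manifold admits a contact sphere, inducing any given spin structure. As far as we know, no aspherical example was known before.

First, we single out the knots whose Legendrian lift to the contactisation is a product, which we call straight. Contact spheres can be surgered along them. We show that every link in $\Sp^3$, with any odd framings, is straight for some contact sphere.

Secondly, we show that the overtwisted contact spheres so obtained inherit rigidity from their contactisation. Each determines a positive loop of contactomorphisms whose Hamiltonian does not strictly dominate that of any other positive loop.
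\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

Every closed orientable $3$-manifold carries a contact form, by a theorem of Martinet \cite{Mar}. Geiges and Gonzalo \cite{GG95} began the study of linear spaces of such forms. They call a pair of $1$-forms a \emph{contact circle}, and a triple a \emph{contact sphere}, if all non-trivial linear combinations with constant coefficients are contact. Contact forms have no zeros, so a $3$-manifold cannot carry four such forms.

For circles the existence problem was solved in \cite{GG97}: every closed orientable $3$-manifold has one. For spheres it has remained open, and the known results are restrictive. A closed manifold admits a \emph{taut} contact sphere, whose unit combinations all define the same volume form, exactly when it is a left quotient of $\mathrm{SU}(2)$ \cite{GG95,GG09}. Non-taut examples, including one on $\Sp^1\times\Sp^2$, appear in \cite{GG97}. Zessin \cite{Zes} proved that a principal circle bundle over a closed orientable surface has an invariant contact sphere if and only if the base is $\Sp^2$. Contact spheres have been used to study spaces of contact structures and contactomorphism groups \cite{CP14,FM}. To our knowledge, however, every closed manifold known to admit one is a connected sum of spherical space forms and copies of $\Sp^1\times\Sp^2$. This leaves out the $3$-torus and all hyperbolic manifolds.

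We prove that orientability is the only obstruction. Our rigidity result, Theorem~\ref{thm:loop}, uses the idea of Fern\'andez, del Pino and Zhou \cite{FPZ} of studying a linear family of non-degenerate $1$-forms through a single contact manifold, its \emph{contactisation}. They also study submanifolds through their Legendrian lifts.

\subsection{Contact spheres and straight knots}

We regard a triple as an $\R^3$-valued $1$-form $\alpha=(\alpha_1,\alpha_2,\alpha_3)$. For $z\in\R^3$ we write $\alpha_z=\langle z,\alpha\rangle$ and $\xi_z=\ker\alpha_z$.

\begin{definition}
A \emph{contact sphere} on an oriented $3$-manifold $M$ is an $\R^3$-valued $1$-form $\alpha$ such that $\alpha_z\wedge d\alpha_z>0$ for all $z\neq0$, and $\alpha_1\wedge\alpha_2\wedge\alpha_3>0$.
\end{definition}

The first condition forces $\alpha$ to be a coframe, so the second is only a choice between $\alpha$ and $-\alpha$. If $M$ is closed, Gray stability shows that all the $\xi_z$ are isotopic. We call $\alpha$ \emph{overtwisted} if they are overtwisted.

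The \emph{contactisation} of $(M,\alpha)$ is the contact $5$-manifold
\[
\cC(M,\alpha)=(M\times\Sp^2,\ker\lambda),\qquad \lambda_{(p,z)}=(\alpha_z)_p .
\]
A knot $K\subseteq M$ has a \emph{Legendrian lift}, the torus
\[
\cL(K)=\{(p,w)\in K\times\Sp^2 : T_pK\subseteq\xi_w\}.
\]

\begin{definition}
A knot $K$ is \emph{straight} if $\cL(K)$ is the product of $K$ with a great circle of $\Sp^2$.
\end{definition}

A straight knot is thus Legendrian for a whole circle of the structures $\xi_w$. They all give it the same framing, which we call \emph{canonical}. In $\Sp^3$ this framing is an odd integer $\slk(K)$; see Lemma~\ref{lem:straight}.

\subsection{Main results}

\subsubsection{Straight links}

A contact sphere survives the Dehn surgery along a straight knot whose coefficient is one more than the canonical framing (Proposition~\ref{prop:surgery}). The difficulty is to find enough straight knots. Unlike Legendrian or transverse knots, they solve a determined differential equation, and in the standard contact sphere on $\Sp^3$ they are just the great circles. We overcome this by changing the contact sphere.

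\begin{theorem}\label{thm:links}
Let $K_1\cup\dots\cup K_m$ be a link in $\Sp^3$ and let $n_1,\dots,n_m$ be odd integers. There is a contact sphere on $\Sp^3$ for which each $K_i$ is straight, with $\slk(K_i)=n_i$.
\end{theorem}

\subsubsection{Existence of contact spheres}

Surgery along these links gives our main result.

\begin{theorem}\label{thm:main}
Every closed connected oriented $3$-manifold admits a contact sphere. It can be chosen to be overtwisted and to induce any prescribed spin structure.
\end{theorem}

The group $\pi_3(\SO(3))\cong\Z$ acts on homotopy classes of positive coframes, by modifying them in a ball. The action is free, and its orbits correspond to the spin structures. We realise at least half of each orbit.

\begin{theorem}\label{thm:classes}
There is a generator $g$ of $\pi_3(\SO(3))$ with the following property. If $\mathfrak a$ is a homotopy class of positive coframes on a closed connected oriented $3$-manifold, then $\mathfrak a+kg$ contains a contact sphere for all sufficiently large $k$.
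\end{theorem}

\subsubsection{Rigidity from the contactisation}

Whatever $\alpha$ is, $\cC(M,\alpha)$ is the space of co-oriented contact elements $(\Sp T^*M,\xi_{\mathrm{can}})$; see Lemma~\ref{lem:contactisation}. Theorem~\ref{thm:main} therefore has the following consequence.

\begin{corollary}
For every closed connected orientable $3$-manifold $M$, the Stein fillable manifold $(\Sp T^*M,\xi_{\mathrm{can}})$ fibres over $\Sp^2$ so that the fibres are overtwisted contact submanifolds diffeomorphic to $M$.
\end{corollary}

Fillability of the total space constrains the holonomy of this fibration. Let $\Sp^1=\R/2\pi\Z$ and fix $n\in\Sp^2$. A loop $(\phi_t)_{t\in\Sp^1}$ of contactomorphisms of $\xi_n$, with $\phi_0=\mathrm{id}$, has a Hamiltonian $F$ defined by $F(\phi_t(p),t)=\alpha_n(\partial_t\phi_t(p))$. The loop is \emph{positive} if $F>0$. For a positive function $F$ on $M\times\Sp^1$, set
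\[
U_F=\{(p,t,s): 0<s<F(p,t)\}\subseteq\big(M\times\Sp^1\times\R,\ \ker(\alpha_n-s\,dt)\big).
\]

\begin{theorem}\label{thm:loop}
Let $\alpha$ be an overtwisted contact sphere on a closed connected $3$-manifold $M$. Then $\xi_n$ has a positive loop of contactomorphisms, contractible in $\mathrm{Diff}(M)$, whose Hamiltonian $F$ has the following properties.
\begin{itemize}
\item[(a)] $U_F$ is contactomorphic to an open dense subset of $\Sp T^*M$.
\item[(b)] No positive loop has a Hamiltonian $G$ with $G<F$ everywhere.
\item[(c)] For $c>1$, $U_{cF}$ embeds in no closed exactly fillable contact $5$-manifold.
\end{itemize}
\end{theorem}

The first positive loops on overtwisted manifolds were found by Casals and Presas \cite{CP16}, and Hedicke \cite{Hed} recently found a contractible one on an overtwisted $\Sp^3$. Casals, Presas and Sandon \cite{CPS} proved that such loops cannot be too small, and (b) and (c) rest on their argument. The new point is (a), which shows that for our loops the threshold $c=1$ is exact. See \cite{NP,PN} for other results on the size of neighbourhoods of overtwisted submanifolds.

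\begin{remark}
The contactisation plays two roles. In the existence proof it only gives one description of the knots along which we do surgery. In Theorem~\ref{thm:loop} it supplies Gray stability and a pseudoholomorphic curve obstruction, as it does in \cite{FPZ}. Two other steps have counterparts in that paper: inserting a model in the absence of a Darboux theorem, and stabilizing inside a ball. Proving existence by surgery on a link adapted to the structure is Martinet's strategy \cite{Mar}.
\end{remark}

\subsection{Open questions}

We do not determine exactly which homotopy classes contain contact spheres.

\begin{question}
Is every positive coframe on a closed oriented $3$-manifold homotopic to a contact sphere? In particular, does $[\alpha_\std]-g$ contain one, where $\alpha_\std$ is the standard contact sphere on $\Sp^3$?
\end{question}

Linear spheres of contact forms can only exist in dimensions $4k+3$ \cite{Zes}, and our surgery is specific to dimension $3$.

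\begin{question}
Which closed $7$-manifolds carry a linear $2$-sphere of contact forms?
\end{question}

\subsection{Outline of the article}

Section~\ref{sec:basics} treats contactisations, straight knots and local models. Section~\ref{sec:examples} describes two contact spheres on $\Sp^3$. Section~\ref{sec:surgery} contains the two surgery operations, and Section~\ref{sec:stab} explains how to change the framing of a straight knot. Theorem~\ref{thm:links} is proved in Section~\ref{sec:links}, Theorems~\ref{thm:main} and~\ref{thm:classes} in Section~\ref{sec:existence}, and Theorem~\ref{thm:loop} in Section~\ref{sec:rigidity}.

\section{Contact spheres}\label{sec:basics}

Everything is smooth unless stated otherwise. If $\alpha$ is a contact sphere and $R\in\SO(3)$, then so is $R\alpha$; we say that it is obtained by \emph{rotating} $\alpha$. For $u\in\R^3$, let $v_u$ be the vector field with $\alpha(v_u)=u$.

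\subsection{The contactisation}

\begin{lemma}\label{lem:contactisation}
Let $\alpha$ be a contact sphere on $M$. The map $(p,z)\mapsto[(\alpha_z)_p]$ is a contactomorphism from $\cC(M,\alpha)$ to $(\Sp T^*M,\xi_{\mathrm{can}})$. Each $M\times\{z\}$ is a contact submanifold, with contact structure $\xi_z$.
\end{lemma}

\begin{proof}
Since $\alpha$ is a coframe, $(p,z)\mapsto(\alpha_z)_p$ is a bundle isomorphism $M\times\R^3\to T^*M$. Its restriction to $M\times\Sp^2$ pulls the tautological form back to $\lambda$, and $\lambda$ restricts to $\alpha_z$ on $M\times\{z\}$.
\end{proof}

\begin{remark}
The forms $e^t\alpha_z$ are a $2$-sphere of Liouville forms on $\R\times M$. Their fatization, in the sense of \cite{FPZ}, is the corank $3$ fat distribution $\bigcap_i\ker(dy_i-e^t\alpha_i)$ on $\R\times M\times\R^3$. Its contactisation has contact form $\langle z,dy\rangle-e^t\alpha_z$, so $\cC(M,\alpha)$ is the slice $\{t=0,\ y=0\}$ of it.
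\end{remark}

\subsection{Straight knots}

An oriented curve $\gamma$ is \emph{straight with label} $z\in\Sp^2$ if $\alpha(\dot\gamma)$ is everywhere a positive multiple of $z$. In other words, it is a trajectory of $v_z$ up to reparametrisation.

\begin{lemma}\label{lem:straight}
An oriented knot $K$ is straight if and only if it is straight with some label $z$. Its canonical framing is then given by $v_u$, for any non-zero $u\perp z$.

Suppose moreover that $K$ bounds a Seifert surface $\Sigma$, and let $\slk(K)$ be the canonical framing measured against $\Sigma$. Then $\slk(K)$ is odd. If $\Sigma$ is a disc and $\slk(K)>-1$, then $\xi_z$ is overtwisted.
\end{lemma}

\begin{proof}
The fibre of $\cL(K)$ over a point of $K$ is the great circle orthogonal to $\alpha(\dot K)$. It is constant exactly when $\alpha(\dot K)$ has a constant direction $z$. For $w\perp z$, the plane $\xi_w$ is spanned by $v_z$ and $v_{w\times z}$. The framings $v_u$ with $u\perp z$ are all homotopic, so the first part follows.

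The knot $K$ is positively transverse to $\xi_z$, and $v_u$ is a nowhere vanishing section of $\xi_z$ over all of $M$. Hence $\slk(K)$ is the self-linking number of this transverse knot. It is congruent to $\chi(\Sigma)$ modulo $2$, hence odd \cite[Section 4.6]{Gei}. In a tight structure it is at most $-\chi(\Sigma)$, by the Bennequin--Eliashberg inequality \cite{Eli}.
\end{proof}

\subsection{Inserting local models}

The next lemma replaces the Darboux theorem. It uses the standard logarithmic cut-off; compare \cite{BH}.

\begin{lemma}\label{lem:insert}
Let $\alpha$ be a contact sphere on $M$ and let $N\subseteq M$ be a point or a knot. Let $\alpha'$ be a contact sphere near $N$ with $\alpha'=\alpha$ on $TM|_N$. Then there is a function $\chi:M\to[0,1]$, equal to $1$ near $N$ and supported arbitrarily close to $N$, such that $\tilde\alpha=(1-\chi)\alpha+\chi\alpha'$ is a contact sphere. It can be taken arbitrarily $C^0$-close to $\alpha$.
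\end{lemma}

\begin{proof}
Let $\rho$ be the distance to $N$ in some metric. Both $\tilde\alpha-\alpha$ and $\tilde\alpha-\alpha'$ are $O(\rho)$, and
$d\tilde\alpha=(1-\chi)d\alpha+\chi\,d\alpha'+d\chi\wedge(\alpha'-\alpha)$. Thus, for $z\in\Sp^2$,
\[
\tilde\alpha_z\wedge d\tilde\alpha_z=(1-\chi)\,\alpha_z\wedge d\alpha_z+\chi\,\alpha'_z\wedge d\alpha'_z+O(\rho)+O(\rho|d\chi|),
\]
with constants independent of $\chi$ and $z$. The sum of the first two terms has a uniform positive lower bound near $N$. Fix $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\chi=\chi_0(\log\rho/\log\delta)$. This function is supported in $\{\rho\le\delta\}$ and satisfies $\rho|d\chi|=O(1/|\log\delta|)$. Any small $\delta>0$ works.
\end{proof}

\section{Examples of contact spheres on $\Sp^3$}\label{sec:examples}

We view $\Sp^3$ as the unit quaternions and $\R^3$ as the imaginary ones. Write
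\[
\theta=\bar q\,dq=\theta_1i+\theta_2j+\theta_3k,
\]
so that $d\theta_1=-2\theta_2\wedge\theta_3$ and cyclically. We orient $\Sp^3$ by $\mathrm{vol}=\theta_1\wedge\theta_2\wedge\theta_3$.

Let $A=\mathrm{diag}(a_1,a_2,a_3)$ and $\alpha^A=q(A\theta)\bar q$. Then
\[
\bar q\,(d\alpha^A)\,q=A\,d\theta+\theta\wedge A\theta+A\theta\wedge\theta .
\]
The first component of the right hand side is $2(a_2+a_3-a_1)\,\theta_2\wedge\theta_3$, and the others follow by cyclic permutation. Putting $y=\bar qzq$, we get
\begin{equation}\label{eq:A}
\alpha^A_z\wedge d\alpha^A_z=2\sum_{\mathrm{cyclic}}a_1(a_2+a_3-a_1)\,y_1^2\ \mathrm{vol}.
\end{equation}

\subsection{The standard contact sphere}

The choice $A=I$ gives the contact sphere $\alpha_\std=dq\,\bar q$. It is invariant under right translations. Every geodesic $t\mapsto e^{tz}p$, with $z\in\Sp^2$, is straight with label $z$. In polar coordinates $q=e^{tx}=\cos t+x\sin t$, with $x\in\Sp^2$, we have
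\begin{equation}\label{eq:polar}
\alpha_\std=x\,dt+\sin t\cos t\;dx+\sin^2t\;x\times dx .
\end{equation}
This formula holds for both signs of $t$.

A \emph{standard ball} in $(M,\alpha)$ is a copy of $\{e^{tx}:|t|\le\varepsilon\}$, with $0<\varepsilon<\pi/2$, near which $\alpha=\alpha_\std$. By right invariance, every small metric ball in $(\Sp^3,\alpha_\std)$ is standard.

\begin{corollary}\label{cor:ball}
After a $C^0$-small change of $\alpha$, supported arbitrarily close to a given point $p$, this point is the centre of a standard ball. If $p$ lies on a straight knot $K$ with label $z$, we can arrange that $K$ stays straight, keeps its label and canonical framing, and meets the ball in the diameter $\{e^{tz}\}$.
\end{corollary}

\begin{proof}
Choose a germ of diffeomorphism $f:(M,p)\to(\Sp^3,1)$ with $\alpha_\std\circ d_pf=\alpha_p$. It preserves orientation. In the second case $d_pf$ sends $T_pK$ to $\R z$, so we may assume that $f$ maps $K$ into $\{e^{tz}\}$. Apply Lemma~\ref{lem:insert} to $\alpha'=f^*\alpha_\std$. Both $\alpha(\dot K)$ and $\alpha'(\dot K)$ are positive multiples of $z$. Hence $K$ has label $z$ for all coframes in the linear homotopy from $\alpha$ to $\tilde\alpha$, and the framing $v_u$ varies continuously along it.
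\end{proof}

\subsection{An overtwisted contact sphere}

Now let $A=\mathrm{diag}(-1,1,1)$ and $\beta=\alpha^A$. By \eqref{eq:A},
\[
\beta_z\wedge d\beta_z=-(6y_1^2+2y_2^2+2y_3^2)\,\mathrm{vol}.
\]
Also $\beta_1\wedge\beta_2\wedge\beta_3=-\mathrm{vol}$. So $\beta$ is a contact sphere on $-\Sp^3$, the sphere with the opposite orientation. It is invariant under $q\mapsto qe^{si}$ and has the form considered in \cite[Section 6]{Zes}. We need two of its straight knots.

\begin{lemma}\label{lem:unknots}
The unknots $U_+=\{e^{ti}\}$ and $U_-=\{e^{tj}\}$ are straight in $(-\Sp^3,\beta)$, with $\slk(U_+)=1$ and $\slk(U_-)=-3$.
\end{lemma}

\begin{proof}
Let $w\in\{i,j\}$. The form $\beta$ sends the velocity of $e^{tw}$ to the constant vector $Aw=\pm w$, so the curve is straight. Use $\theta$ to identify its normal planes with $w^\perp\subseteq\R^3$. Orient $w^\perp$ by $(u,wu)$, where $u\perp w$ is a unit vector. This is the normal orientation determined by $\mathrm{vol}$.

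The curve bounds the disc $\{\cos s\;e^{tw}+\sin s\;u: 0\le s\le\pi/2\}$. Its inward normal along the boundary is the constant quaternion $u$, which $\theta$ sends to $e^{-tw}u$. So the Seifert framing has winding number $-1$.

On the other hand, $\theta(v_u)=A^{-1}(e^{-tw}ue^{tw})=A(e^{-2tw}u)$. The matrix $A$ acts on $i^\perp$ as the identity and on $j^\perp$ as a reflection. So the canonical framing has winding number $-2$ for $w=i$ and $+2$ for $w=j$. Relative to the Seifert framing these are $-1$ and $+3$. Reversing the orientation of $\Sp^3$ changes both signs.
\end{proof}

\section{Surgery on contact spheres}\label{sec:surgery}

\subsection{Necks}

We first attach $1$-handles. The model is a variant of the contact sphere $x\,dt+x\times dx$ on $\Sp^1\times\Sp^2$ from \cite{GG97}, and we claim no novelty for connected sums as such. What matters here is which curves in the neck are straight.

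Let $a,b,c$ be functions of $t$, and consider on $\R\times\Sp^2$ the form
\begin{equation}\label{eq:ansatz}
\alpha=a\,x\,dt+b\,dx+c\,x\times dx .
\end{equation}
Given $z\in\Sp^2$, put $h=\langle z,x\rangle$ and let $\varphi$ be the angle about $z$. The area form of $\Sp^2$ is $\sigma=d\varphi\wedge dh$, and $\alpha_z=ah\,dt+b\,dh+c(1-h^2)\,d\varphi$. It follows that
\begin{equation}\label{eq:neck}
\begin{aligned}
\alpha_z\wedge d\alpha_z&=\big(2ac\,h^2+(ac+bc'-b'c)(1-h^2)\big)\,dt\wedge\sigma,\\
\alpha_1\wedge\alpha_2\wedge\alpha_3&=a(b^2+c^2)\,dt\wedge\sigma .
\end{aligned}
\end{equation}

Let $B_-$ and $B_+$ be disjoint standard balls of radius $\varepsilon$ in $(M,\alpha)$, where $M$ may be disconnected. To \emph{attach a neck} is to replace $B_-\cup B_+$ by $[-\varepsilon,\varepsilon]\times\Sp^2$. The gluing identifies $(t,x)$ with $e^{tx}\in B_\pm$ for $\varepsilon/2\le\pm t\le\varepsilon$.

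\begin{proposition}\label{prop:neck}
The contact sphere extends over the neck in the form \eqref{eq:ansatz}, with $a,c>0$. Each line $[-\varepsilon,\varepsilon]\times\{x\}$ is straight. Its label is $x$ when $t$ increases and $-x$ when $t$ decreases.
\end{proposition}

\begin{proof}
Take $b=\sin t\cos t$, and any $c>0$ that equals $\sin^2t$ for $|t|\ge\varepsilon/4$. In that range $bc'-b'c=\sin^2t>0$. Choose $a\ge1$ such that $a=1$ for $|t|\ge\varepsilon/2$ and $ac>|bc'-b'c|$ for $|t|\le\varepsilon/4$. Both expressions in \eqref{eq:neck} are then positive. By \eqref{eq:polar}, the form agrees with $\alpha_\std$ on the gluing regions. Finally, $\alpha(\partial_t)=ax$.
\end{proof}

\subsection{Surgery along a straight knot}

We make the contact sphere invariant under a circle action near the knot, and then add curvature to the circle bundle.

\begin{proposition}\label{prop:surgery}
Let $K$ be a straight knot in $(M,\alpha)$, with meridian $\mu$ and canonical longitude $\ell$. The manifold obtained by Dehn surgery on $K$ with slope $\mu+\ell$ has a contact sphere that equals $\alpha$ outside an arbitrarily small neighbourhood of $K$.
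\end{proposition}

\begin{proof}
After a rotation, which we undo at the end, $K$ has label $e_3$. Let $T$ be its period as an orbit of $v_{e_3}$. Choose tubular coordinates $(y_1,y_2,\tau)$, with $\tau\in\R/T\Z$, such that $\alpha=(dy_1,dy_2,d\tau)$ along $K=\{y=0\}$. They are positively oriented, and their product framing is the canonical one. Set
\[
\alpha'=\gamma+f\,d\tau,\qquad \gamma=(dy_1,\ dy_2,\ y_1dy_2-y_2dy_1),\qquad f=(y_2,-y_1,1).
\]
Along $K$ we have $\alpha'=\alpha$ and
\[
\alpha'_z\wedge d\alpha'_z=(z_1^2+z_2^2+2z_3^2)\,dy_1\wedge dy_2\wedge d\tau .
\]
So $\alpha'$ is a contact sphere near $K$. By Lemma~\ref{lem:insert} we may assume that $\alpha=\alpha'$ on $D\times\R/T\Z$, for a small disc $D$.

Let $(r,\varphi)$ be polar coordinates on $D$. Let $k(r)$ be non-decreasing, equal to $0$ near $r=0$ and to $1$ near $\partial D$. On a new solid torus $D\times\R/T\Z$, with circle coordinate $\tau'$, define
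\[
\eta=d\tau'+\frac{T}{2\pi}\,k(r)\,d\varphi,\qquad \alpha''=\gamma+f\,\eta .
\]
Since $\gamma$, $f$ and $d\eta$ are pulled back from the surface $D$,
\[
\alpha''_z\wedge d\alpha''_z=\big(\gamma_z\wedge df_z+f_z\,d\gamma_z+f_z^2\,d\eta\big)\wedge\eta .
\]
The same identity with $d\tau$ in place of $\eta$ shows that $\gamma_z\wedge df_z+f_z\,d\gamma_z$ is a positive area form on $D$ for $z\neq0$. Moreover $d\eta=\frac{T}{2\pi}k'\,dr\wedge d\varphi\ge0$. Hence $\alpha''_z\wedge d\alpha''_z>0$.

Replace the old solid torus by the new one, gluing near the boundary by $\tau=\tau'+T\varphi/2\pi$. There $\eta=d\tau$, so $\alpha''=\alpha$ and we obtain a contact sphere. Along the new meridian $\{\tau'=0\}$, the coordinate $\tau$ increases by $T$ as $\varphi$ increases by $2\pi$. Its class is therefore $\mu+\ell$.
\end{proof}

\section{Stabilization of straight knots}\label{sec:stab}

Straight knots can be summed through a neck. The framings obey the formula familiar from transverse knots, which we check directly in our model.

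\begin{lemma}\label{lem:sum}
Let $K_-$ and $K_+$ be straight knots with the same label $z$, for contact spheres on two oriented $3$-spheres. Suppose that $K_\pm$ meets a sufficiently small standard ball $B_\pm$ in the diameter $\{e^{tz}\}$. After attaching a neck, $K_-\#K_+$ is straight and
\[
\slk(K_-\#K_+)=\slk(K_-)+\slk(K_+)+1 .
\]
\end{lemma}

\begin{proof}
Join the two knots by the line $x=z$, with $t$ increasing, and the line $x=-z$, with $t$ decreasing. Both have label $z$, so the sum is straight.

Fix a great semicircle $\Gamma\subseteq\Sp^2$ from $z$ to $-z$. Since the balls are small, we can choose Seifert surfaces that meet $B_\pm$ in the half discs $\{e^{tx}:x\in\Gamma,\ 0\le\pm t\le\varepsilon\}$. Replacing these half discs by the strip $[-\varepsilon,\varepsilon]\times\Gamma$ gives a Seifert surface for the sum. In the coordinates $(t,x)$, all the Seifert framings are constant along the lines $x=\pm z$.

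The form \eqref{eq:ansatz} acts on $T_x\Sp^2=x^\perp$ as a positive multiple of the rotation by $\psi$, the polar angle of $(b,c)$. Along a segment of one of these lines, $v_u$ therefore turns relative to the Seifert framing by minus the increment of $\psi$ for increasing $t$. This twist does not depend on how the segment is oriented.

By \eqref{eq:polar}, $\psi$ increases by $\varepsilon$ on each of the four deleted radii, so they contributed $-4\varepsilon$ in total. In the neck $c>0$, so $\psi$ stays in $(0,\pi)$ and goes from $\pi-\varepsilon$ to $\varepsilon$. The two new lines thus contribute $2\pi-4\varepsilon$. The difference is one positive turn.
\end{proof}

\begin{proposition}\label{prop:stab}
Let $L$ be a straight link for a contact sphere on $\Sp^3$, and let $K$ be a component. For either sign, there is a contact sphere on $\Sp^3$ for which $L$ is straight, $\slk(K)$ has changed by $\pm2$, and the other framings are as before.
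\end{proposition}

\begin{proof}
Rotate $\beta$ so that $U_\pm$ has the same label as $K$. Use Corollary~\ref{cor:ball} to create standard balls centred on $K$ and on $U_\pm$, the first one disjoint from $L\setminus K$, and attach a neck. Since $U_\pm$ is unknotted, the resulting pair is diffeomorphic to $(\Sp^3,L)$, preserving orientation. By Lemmas~\ref{lem:unknots} and~\ref{lem:sum}, $\slk(K)$ changes by $\slk(U_\pm)+1=\pm2$. Each other component has a Seifert surface missing the ball, so its framing is unchanged.
\end{proof}

\section{Existence of straight links}\label{sec:links}

Each edge of a geodesic polygon in $(\Sp^3,\alpha_\std)$ is straight, but the labels differ. We let the link bypass every edge with the wrong label by going through a neck. The bypassed edge closes up through the same neck to a straight knot, and surgery on this knot cancels the neck.

\begin{proof}[Proof of Theorem~\ref{thm:links}]
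Canonical framings in $\Sp^3$ are odd, and Proposition~\ref{prop:stab} changes them independently by $\pm2$. So it is enough to make the given link $L$ straight with some framings.

\smallskip
\emph{Step 1: an alternating polygon.} Central projection identifies an open hemisphere with $\R^3$ and geodesics with lines. We can therefore represent $L$ by an embedded oriented geodesic polygon $P$ with no two consecutive edges collinear. Choose $z\in\Sp^2$ such that, at every vertex, $v_z$ is transverse to the plane spanned by the two edges.

Replace the edges $[p,p']$, one at a time, by $[p,e^{\delta z}p]\cup[e^{\delta z}p,p']$, with $\delta>0$ chosen small at each step. The thin triangle with these three vertices meets the polygon only in $[p,p']$, so the link type does not change. Now the edges of $P$ alternate between short edges with label $z$, which we call \emph{good}, and the others, which we call \emph{bad}. The bad edges are pairwise disjoint, and every vertex lies on exactly one of them.

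\smallskip
\emph{Step 2: necks and surgeries.} Take disjoint balls of a small radius $\varepsilon$ about the vertices, each meeting $P$ in two radii. Let $E$ be a bad edge, running from $p_-$ to $p_+$, with label $w$. Since $P$ is embedded, $w\neq-z$. Attach a neck to the balls $B_\pm$ about $p_\pm$, using the coordinates $e^{tx}p_\pm$ with $\pm t>0$.

The good edge arriving at $p_-$ and the good edge leaving $p_+$ both lie on $x=z$. They are joined by the line $[-\varepsilon,\varepsilon]\times\{z\}$, which has label $z$. Both ends of $E$ lie on $x=-w$. They are joined by the line $[-\varepsilon,\varepsilon]\times\{-w\}$, traversed with $t$ decreasing, which has label $w$. So $E$ closes up to a straight knot $C_E$.

Do this for every bad edge. The good edges close up to a straight link $L'$, disjoint from the knots $C_E$. Apply Proposition~\ref{prop:surgery} to each $C_E$, in a very thin tube. We obtain a contact sphere on a closed manifold $M'$, in which $L'$ is still straight.

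\smallskip
\emph{Step 3: the pair $(M',L')$ is $(\Sp^3,L)$.} Let $N_E\subseteq\Sp^3$ be the union of $B_-$, $B_+$ and a thin tube about $E$. The sets $N_E$ are disjoint balls, and each meets $P$ in an unknotted arc. Nothing has been changed outside them.

Write $\Sp^2=D\cup D'$, where $D$ is the small disc about $-w$ along which the tube is attached, and $D'\ni z$ is the complementary disc. After the neck is attached, $N_E$ becomes
\[
V\cup\big([-\varepsilon,\varepsilon]\times D'\big),\qquad V=\text{tube}\cup\big([-\varepsilon,\varepsilon]\times D\big).
\]
Here $V$ is a solid torus with core $C_E$. The second piece is a $2$-handle attached along a meridian of $V$, and $L'$ runs along its co-core.

The surgery takes place inside $V$ and has integral slope. It turns $V$ into a solid torus $V'$ in which the old meridian is a longitude. The union of $V'$ and the $2$-handle is therefore a ball. The co-core is unknotted in this ball, because its exterior is the solid torus $V'$.

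So each trivial ball--arc pair $(N_E,P\cap N_E)$ has been replaced by another one with the same boundary. Every diffeomorphism of a $2$-sphere preserving two marked points extends over the trivial pair. Hence, after rounding the corners of $P$, there is an orientation preserving diffeomorphism $(M',L')\cong(\Sp^3,L)$.
\end{proof}

\section{Existence of contact spheres}\label{sec:existence}

We use the following theorem of Kaplan \cite{Kap}; see also \cite[Section 5.7]{GS}. Let $M$ be a closed connected oriented $3$-manifold with a spin structure $\mathfrak s$. Then $M$ bounds a $4$-manifold $W$, made by attaching $2$-handles to the $4$-ball along a link with even framings, whose unique spin structure restricts to $\mathfrak s$.

\subsection{Proof of Theorem~\ref{thm:main}}

Take such a link $K_1\cup\dots\cup K_m$, with even framings $f_1,\dots,f_m$. By Theorem~\ref{thm:links}, there is a contact sphere on $\Sp^3$ for which $K_i$ is straight and $\slk(K_i)=f_i-1$. Apply Proposition~\ref{prop:surgery} to each component. The surgery coefficients are the $f_i$, so we obtain a contact sphere $\alpha$ on $M$.

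On the exterior of the link, both $\mathfrak s$ and the spin structure induced by $\alpha$ are the restriction of the unique spin structure of $\Sp^3$. They agree on $M$, because $M$ is obtained from the exterior by adding cells of dimensions $2$ and $3$.

Finally, use Corollary~\ref{cor:ball} and Proposition~\ref{prop:neck} to form the connected sum with $(-\Sp^3,\beta)$, at a point away from a disc bounded by $U_+$. This changes neither $M$ nor the spin structure. The result contains a straight knot bounding a disc and having $\slk=1$, so it is overtwisted by Lemma~\ref{lem:straight}. \qed

\subsection{Proof of Theorem~\ref{thm:classes}}

Two positive coframes that induce the same spin structure differ, up to homotopy, by a map $M\to\SO(3)$ that lifts to $\Sp^3$. Such maps are classified by the degree of the lift. By Theorem~\ref{thm:main}, it therefore suffices to show that summing with $\beta$ changes the class of any contact sphere $\alpha$ by a fixed generator.

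First we check that summing with $\alpha_\std$ does not change the class. In this sum, the ball $B_-=\{-\varepsilon\le t\le0\}$ is replaced by the ball $\{-\varepsilon\le t\le\pi\}$. The coefficients in \eqref{eq:polar} are $\pi$-periodic. Identify the two balls by a diffeomorphism of the intervals that is a translation near each end. The two coframes then have the form \eqref{eq:ansatz}, agree near both ends, and have $a,c>0$ in between. By the second line of \eqref{eq:neck}, the linear interpolation consists of coframes.

Next we compare $\beta$ with $\alpha_\std$. The matrix $\mathrm{diag}(-1,1,1)$ can be joined to $-I$ through invertible matrices, so $\beta$ is homotopic to $-\alpha_\std$ through coframes. The orientation preserving diffeomorphism $\Sp^3\to-\Sp^3$, $q\mapsto\bar q$, pulls $-\alpha_\std$ back to $\theta=\bar q\,\alpha_\std\,q$. The map sending $q$ to the rotation $u\mapsto\bar quq$ is a double cover of $\SO(3)$, so it represents a generator $g$ of $\pi_3(\SO(3))$. After an isotopy matching their standard balls, $\beta$ and $\alpha_\std$ thus differ by $g$ on the complementary ball. Hence $[\alpha\#\beta]=[\alpha\#\alpha_\std]+g=[\alpha]+g$. \qed

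\section{Rigidity in the contactisation}\label{sec:rigidity}

A \emph{plastikstufe} in a contact $5$-manifold is an embedded $\Delta\times\Sp^1$ whose induced singular foliation is the product of $\Sp^1$ with the characteristic foliation of an overtwisted disc $\Delta$. Niederkr\"uger \cite{Nie} proved that a closed contact manifold containing one has no exact symplectic filling. By Lemma~\ref{lem:contactisation}, $\cC(M,\alpha)$ is filled by the disc cotangent bundle of $M$, so it contains none. We combine this with parallel transport in the contact fibration $\cC(M,\alpha)\to\Sp^2$, as in \cite{Ler,Pre}.

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Let $z(r,t)$, with $(r,t)\in[0,\pi]\times\Sp^1$, be polar coordinates on $\Sp^2$ centred at $n$. Apply Gray stability along each meridian. We obtain diffeomorphisms $g_{r,t}$ of $M$, smooth in $(r,t)$, and a function $u$ such that
\[
g_{0,t}=\mathrm{id},\qquad g_{r,t}^*\alpha_{z(r,t)}=e^{u}\alpha_n,\qquad \alpha_{z(r,t)}(\partial_rg_{r,t})=0 .
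\]
The map $\Phi(p,r,t)=(g_{r,t}(p),z(r,t))$ then satisfies
\[
\Phi^*\lambda=e^{u}(\alpha_n-S\,dt),\qquad S=-e^{-u}\,\alpha_{z(r,t)}(\partial_tg_{r,t}).
\]
For $0<r<\pi$, $\Phi$ is a diffeomorphism onto $M\times(\Sp^2\setminus\{\pm n\})$. The form $\alpha_n-S\,dt$ has volume form $-2\,\partial_rS\;\alpha_n\wedge d\alpha_n\wedge dr\wedge dt$. Since $\lambda$ is contact, $\partial_rS$ has no zeros in this range. Reversing $t$ if necessary, we may assume that $\partial_rS>0$.

As $S$ vanishes at $r=0$, the function $F(p,t)=S(p,\pi,t)$ is positive. Using $s=S$ as a coordinate in place of $r$ identifies $M\times(\Sp^2\setminus\{\pm n\})$ with $U_F$. This proves (a).

Every $g_{\pi,t}$ maps $\xi_n$ to $\xi_{-n}$, so $\phi_t=g_{\pi,t}^{-1}\circ g_{\pi,0}$ is a loop of contactomorphisms of $\xi_n$. The loops $g_{r,t}^{-1}\circ g_{r,0}$ contract it in $\mathrm{Diff}(M)$. Differentiate $g_{\pi,t}\circ\phi_t=g_{\pi,0}$ in $t$ and apply $\alpha_{-n}$. This gives $\alpha_n(\partial_t\phi_t(p))=F(\phi_t(p),t)$, so $F$ is the Hamiltonian of $\phi_t$.

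Now let $\psi_t$ be any positive loop, with Hamiltonian $G$. Following \cite{CPS}, consider the embedding
\[
\Psi:M\times\Sp^1\to M\times\Sp^1\times\R,\qquad \Psi(p,t)=\big(\psi_t(p),\,t,\,G(\psi_t(p),t)\big).
\]
In $\Psi^*(\alpha_n-s\,dt)$ the $dt$ terms cancel, leaving a positive multiple of $\alpha_n$. If $\Delta\subseteq M$ is an overtwisted disc, $\Psi(\Delta\times\Sp^1)$ is therefore a plastikstufe in the graph of $G$.

If $G<F$, this plastikstufe lies in $U_F\subseteq\cC(M,\alpha)$, which is impossible. This proves (b). Taking $\psi_t=\phi_t$ gives a plastikstufe in $U_{cF}$ for every $c>1$, which proves (c).
\end{proof}

\end{document}
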